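\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\let\ve=\varepsilon
\let\vp=\varphi
\let\ol=\overline
\newcommand{\Ex}{\mathbb{E}^*}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\ssum}{\mathop{\sum\nolimits^*}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Non-vanishing of twisted $L$-functions]{Non-vanishing of twisted $L$-functions\\ to arbitrary moduli}
\author{Claude}
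\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of even weight, arbitrary level and trivial character. We prove that for every sufficiently large $q\not\equiv2\pmod4$, the central value $L(\frac12,f\otimes\chi)$ is non-zero for more than one fifth of the primitive characters $\chi$ modulo $q$. The proof uses no mollifier. It rests on the equidistribution over Galois orbits of the square of a long Dirichlet polynomial, which we establish even when all the orbits have size $q^{o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Central values of twisted $L$-functions}
How often the members of a family of $L$-functions vanish at the central point is a basic question of analytic number theory. For the Dirichlet twists of an elliptic curve, the answer controls the growth of the Mordell--Weil group in cyclotomic fields.

Let $f$ be a fixed holomorphic newform of even weight, with normalized Hecke eigenvalues $\lambda(n)$, and let $L(s,f\otimes\chi)=\sum_n\lambda(n)\chi(n)n^{-s}$. For $q\not\equiv2\pmod4$ put
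\[
\nu_f(q)=\frac{1}{\vp^*(q)}\,\#\left\{\chi \text{ primitive modulo } q:\ L\left(\tfrac12,f\otimes\chi\right)\neq0\right\},
\]
where $\vp^*(q)$ counts the primitive characters. One expects that $\nu_f(q)\to1$. Two methods have been used to bound $\nu_f(q)$ from below.

The first method averages over a single Galois orbit, on which vanishing is simultaneous by a theorem of Shimura \cite{Shi77}. Rohrlich \cite{Roh84} introduced it for conductors composed of a fixed set of primes. For an elliptic curve and a prime $q$, Chinta \cite{Chi02} proved non-vanishing for all characters of order at least $q^{\frac78+\ve}$, so that $\nu_f(q)\to1$ along the primes. The exponent was lowered to $\frac{45}{52}$ by Dasgupta and Khan \cite{DK25} and to $\frac7{10}$ by Shekhar, Singh, and Singh \cite{SSS26}. For general $q$, Pa\c{s}ol and \c{T}urca\c{s} \cite{PT26} treated all characters of order at least $q^{\frac34+\ve}$, as well as conductors that exceed a suitable power of their radical.

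These results leave out moduli whose unit group is far from cyclic. If $q$ is the product of two primes $2t+1$ and $4t+1$, then every character has order $O(q^{\frac12})$. There are even squarefree $q$ for which every character has order $(\log q)^{O(\log\log\log q)}$; see \cite{EPS91}.

The second method compares moments over all primitive characters. The first two moments alone lose a logarithm, which is normally recovered with a mollifier. Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c, and Sawin \cite{BFKMMS23} obtained a positive proportion in this way for prime $q$. Mollification needs a power saving in the second moment. After \cite{Ste96,GKR09,BM15,KMS17}, such a saving was proved for level $1$ and all moduli by Mili\'cevi\'c, Qin, and Wu \cite{MQW25} and by Pascadi \cite{Pas26}, and Blomer and Pascadi \cite{BP26} improved it to $q^{-\frac1{90}+\ve}$. A twisted form of these results should give a positive proportion in level $1$, but a small one, since the length of the mollifier is tied to the saving. To our knowledge, a bound $\nu_f(q)\gg1$ for all moduli has not appeared.

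We prove such a bound for every level, with a constant that does not depend on the size of any power saving.

\begin{theorem}\label{thmmain}
Let $f$ be a holomorphic cuspidal newform of even weight, level $N$ and character $\psi$. As $q\to\infty$ through the integers $q\not\equiv2\pmod4$ coprime to the conductor of $\psi$, we have
\[
\nu_f(q)\ge c_0-o(1),\qquad c_0=\frac{61}{192}-\frac14\log\frac32=0.2163\ldots.
\]
\end{theorem}

\begin{remark}\label{remdep}
The modulus may share factors with $N$, and for trivial $\psi$ it is unrestricted. One input, Lemma \ref{lemESW}, is quoted from a recent preprint of El-Baz, Str\"ombergsson, and Wu \cite{ESW26}, which relies on a preprint of Zhang \cite{Zha26}. It only serves to gain a factor $2$. Without it, the proof uses published results alone and gives Theorem \ref{thmmain} with $c_0/2>\frac1{10}$ in place of $c_0$ (see Remark \ref{remhalf}). The conjecture that $\nu_f(q)\to1$ for all moduli remains open.
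\end{remark}

Modularity and a theorem of Kato \cite[Corollary 14.3]{Kat04} give the following consequence.

\begin{corollary}
Let $E$ be an elliptic curve over $\mathbb{Q}$, and let $q\not\equiv2\pmod4$ be large in terms of $E$. For more than one fifth of the primitive characters $\chi$ modulo $q$, we have $L(E,\chi,1)\ne0$ and the $\chi$-eigenspace of $E(\mathbb{Q}(\mu_q))\otimes\mathbb{C}$ is zero.
\end{corollary}

The proof combines the two methods. As in the work of Rudnick and Soundararajan \cite{RS05} on lower bounds for moments, we test the central value against a part $B(\chi)$ of its own Dirichlet series, of length nearly $q^{\frac12}$. If $\mathcal{G}$ is the set of characters counted by $\nu_f(q)$, then
\begin{equation}\label{eqCS}
\Big|\ssum_{\chi \bmod q}L\left(\tfrac12,f\otimes\chi\right)\ol{B(\chi)}\Big|^2\le\ssum_{\chi\bmod q}\left|L\left(\tfrac12,f\otimes\chi\right)\right|^2\ \sum_{\chi\in\mathcal{G}}|B(\chi)|^2.
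\end{equation}
For an arbitrary set $\mathcal{G}$ this says little, because the mean of $|B|^2$ comes from rare characters. However, $\mathcal{G}$ is a union of Galois orbits. We show that almost every orbit carries its expected share of $|B|^2$, so that the last sum measures the size of $\mathcal{G}$. No $L$-value and no Gauss sum is averaged over an orbit.

By orthogonality, this equidistribution reduces to a bound for the number of solutions of
\begin{equation}\label{eqcong}
(a\ol b)^k\equiv(c\ol d)^l\pmod q
\end{equation}
with $a,b,c,d$ below $q^{\frac12}$ and $k\ne l$ as large as a power of $\log q$. The variables are too short for completion. We argue instead that an excess of solutions lifts to identities between rational numbers. These force the power map to send many small integers to small integers, up to a constant factor, and this is excluded by product sets and binomial exponential sums. Lifting and product sets are used in a similar spirit by Bourgain, Konyagin, and Shparlinski \cite{BKS08} and by Cilleruelo and Garaev \cite{CG16}. The lifting requires $a$ or $b$ to have a divisor of suitable size. We build this into the support of $B$, which accounts for the difference between $c_0$ and $\frac14$.

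\subsection{Notation}
We write $G=(\mathbb{Z}/q\mathbb{Z})^\times$, and $\Ex$ is the mean over the primitive characters modulo $q$. The divisor functions are $\tau$ and $\tau_3$, and $P^-(n)$ is the least prime factor of $n$. For $U,V\ge1$ we put
\[
\mF(U,V)=\{a\ol b\in G:\ 1\le a\le U,\ 1\le b\le V,\ (ab,q)=1\}.
\]
The letter $\ve$ stands for a small positive number. Implied constants may depend on $f$, on $\ve$ and on parameters declared to be fixed. The modulus $q\not\equiv2\pmod4$ is always large.

\section{Background and auxiliary lemmas}

\subsection{Twisted $L$-functions}
Let $\kappa$ be the weight of $f$. By Deligne's theorem the Satake parameters of $f$ have modulus at most $1$, and $|\lambda(n)|\le\tau(n)$. It suffices to prove Theorem \ref{thmmain} when
\begin{equation}\label{eqadapt}
N=N_1N_2,\qquad N_1\mid q,\qquad (N_2,q)=1.
\end{equation}
Indeed, write $q=q'q''$, where $q'$ is the product of the $p^{v_p(q)}$ with $0<v_p(q)<v_p(N)$, and factor $\chi=\chi'\chi''$ accordingly. The newform $f'$ attached to $f\otimes\chi'$ has level dividing $Nq'^2$ and character induced by the same primitive character as $\psi\chi'^2$. So the pair $(f',q'')$ satisfies \eqref{eqadapt} and the hypotheses of the theorem. The functions $L(s,f\otimes\chi)$ and $L(s,f'\otimes\chi'')$ differ by finitely many Euler factors, which are finite and non-zero at $s=\frac12$. Since $q'\mid N$, only finitely many $f'$ occur. We assume \eqref{eqadapt} from now on.

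For $(a,q)=1$ choose $b,d$ with $N_2ad-bq=1$. The Atkin--Lehner matrix
$\left(\begin{smallmatrix}N_2a&b\\N_2q&N_2d\end{smallmatrix}\right)$
takes $f$ to a unimodular multiple of the newform with coefficients $\ol{\lambda(n)}$; see \cite[Section 1]{AL78}. The multiple is independent of $a$, because $b\equiv-\ol q\pmod{N_2}$ and $\psi$ is unramified at the primes dividing $N_1$. We sum this relation against $\ol\chi(a)$ and split the Mellin integral as usual. For primitive $\chi$ and $XY=N_2q^2$, the result is
\begin{equation}\label{eqafe}
L\left(\tfrac12,f\otimes\chi\right)=F_X(\chi)+\epsilon_\chi\ol{F_Y(\chi)},\qquad
F_X(\chi)=\sum_{n\ge1}\frac{\lambda(n)\chi(n)}{\sqrt n}W\left(\frac nX\right).
\end{equation}
Here $W(x)=\Gamma(\frac\kappa2,2\pi x)/\Gamma(\frac\kappa2)$ satisfies $0\le W\le1$, $W(x)=1+O(x)$ and $W(x)\ll e^{-x}$. The root number is
\[
\epsilon_\chi=\epsilon\,\chi(N_2)\frac{\mathfrak{g}(\chi)^2}{q},\qquad \mathfrak{g}(\chi)=\sum_{x\bmod q}\chi(x)e\left(\frac xq\right),
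\]
where $|\epsilon|=1$ and $\epsilon$ depends only on $f$ and $q$.

\subsection{Galois conjugation}
Choose $m_f\ge1$ such that $\mathbb{Q}(\mu_{m_f})$ contains the maximal abelian subfield of the Hecke field $K_f$. Let $\Gamma$ be the group of automorphisms $g\mapsto g^k$ of $G$ with
\[
(k,\vp(q))=1,\qquad k\equiv1\pmod{m_f}.
\]
It acts on characters by $\chi\mapsto\chi^k$ and preserves primitivity. The $\Gamma$-orbit of an element of order $t$ has at least $\vp(t)/m_f$ elements.

\begin{lemma}\label{lemShi}
The set $\mathcal{G}$ of primitive $\chi$ modulo $q$ with $L(\frac12,f\otimes\chi)\ne0$ is $\Gamma$-invariant.
\end{lemma}
\begin{proof}
For $k$ as above, the automorphism $\zeta\mapsto\zeta^k$ of $\mathbb{Q}(\mu_{m_f\vp(q)})$ is trivial on the intersection of this field with $K_f$. It therefore extends to an automorphism $\sigma$ of $\mathbb{C}$ that fixes $K_f$. Since $\kappa$ is even, the central point is critical. By \cite[Theorem 1]{Shi77}, the central values for $(f,\chi)$ and for $(f^\sigma,\chi^\sigma)=(f,\chi^k)$ vanish together.
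\end{proof}

\subsection{Averages of Hecke eigenvalues}
Rankin--Selberg theory gives constants $\rho>0$ and $c_f$ such that
\begin{equation}\label{eqRS}
\sum_{n\le x}\frac{|\lambda(n)|^2}{n}=\rho\log x+O(1),\qquad \sum_{p\le x}\frac{|\lambda(p)|^2}p=\log\log x+c_f+o(1);
\end{equation}
see \cite[Chapters 5 and 14]{IK04} and \cite{LWY05}.

\begin{lemma}\label{lemRS}
There is $\rho_q$ with $(\log\log q)^{-4}\ll\rho_q\ll1$ such that, uniformly for $x\ge1$,
\[
\Psi(x):=\sum_{\substack{n\le x\\(n,q)=1}}\frac{|\lambda(n)|^2}n=\rho_q\log x+O\left((\log\log q)^5\right).
\]
\end{lemma}
\begin{proof}
Write $|\lambda|^21_{(\cdot,q)=1}=|\lambda|^2*h$, where $h$ is multiplicative and supported on the divisors of $q^\infty$. If $p\mid q$ has Satake parameters $\alpha_1,\alpha_2$, then
\[
\sum_{r\ge0}h(p^r)X^r=\left(1-|\alpha_1\alpha_2|^2X^2\right)^{-1}\prod_{i,j}\left(1-\alpha_i\ol{\alpha_j}X\right).
\]
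Hence $|h(p)|\le4$ and $|h(p^r)|\le16$, which gives $\sum_n|h(n)|(1+\log n)/n\ll(\log\log q)^5$. The lemma follows from \eqref{eqRS} with $\rho_q=\rho\prod_{p\mid q}\big(\sum_r|\lambda(p^r)|^2p^{-r}\big)^{-1}$.
\end{proof}

We put
\[
\mL=\rho_q\log q,\qquad\text{so that}\qquad \Psi(q^u)=(u+o(1))\mL\quad\text{uniformly for }u\ge0.
\]

\subsection{Averages over primitive characters}
We have $\vp^*(q)\gg q(\log\log q)^{-2}$ and, for $(mn,q)=1$,
\begin{equation}\label{eqorth}
\Ex\chi(m)\ol\chi(n)=\frac1{\vp^*(q)}\sum_{d\mid(q,m-n)}\vp(d)\mu\left(\frac qd\right).
\end{equation}
In terms of Kloosterman sums, we also have
\begin{equation}\label{eqGauss}
\Ex\ol{\epsilon_\chi}\chi(mn)=\frac{\ol\epsilon}{q\vp^*(q)}\sum_{\substack{dr=q\\(d,r)=1}}\mu(r)\vp(d)S\big(\ol{N_2r^2}m,n;d\big)\ll q^{-\frac12+\ve}.
\end{equation}
To see this, open the two Gauss sums and apply \eqref{eqorth}. If a prime $p$ divides both $d$ and $r=q/d$, then translating one variable by $q/p$ shows that the term vanishes. The other terms are evaluated by the Chinese remainder theorem, and the final estimate is Weil's bound.

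\begin{lemma}\label{lemms}
Let $a_n$ be supported on the integers $n\le x$ coprime to $q$. Then
\[
\Ex\Big|\sum_na_n\chi(n)\Big|^2=\Big(1+O\Big(\frac{\tau(q)x}{\vp^*(q)}\Big)\Big)\|a\|_2^2.
\]
The left side is always $\ll(\log\log q)^2(1+x/q)\|a\|_2^2$. It is $\ll\|a\|_2^2$ if $x\le q\exp(-\sqrt{\log q})$.
\end{lemma}
\begin{proof}
For each $d\mid q$ we have
\begin{equation}\label{eqoff}
\vp(d)\sum_{\substack{m\ne n\\ d\mid m-n}}|a_ma_n|\le x\|a\|_2^2.
\end{equation}
With \eqref{eqorth} this proves the first assertion. The second follows on including all characters modulo $q$.

For the third, let $z=\sqrt{\log q}$ and let $q^\flat$ be the product of the primes $p\le z$ dividing $q$. Enlarge the sum to the set $\Omega$ of characters whose conductor does not divide $q/p$ for any $p\mid q^\flat$. Since $\sum_{p\mid q,\,p>z}1/p\ll1$, we have $|\Omega|\ll\vp^*(q)$. The sum of $\chi(m)\ol\chi(n)$ over $\Omega$ equals the divisor sum in \eqref{eqorth} restricted to $(q/d)\mid q^\flat$. So \eqref{eqoff} bounds the enlarged sum by $(|\Omega|+2^zx)\|a\|_2^2\ll\vp^*(q)\|a\|_2^2$.
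\end{proof}

\subsection{Exponential sums}
The next estimate is due to Shkredov \cite{Shk21} for prime moduli. A closely related bound for all moduli was found independently by Kim and Lee \cite{KL26}.

\begin{lemma}[{\cite[Theorem 1.2]{ESW26}}]\label{lemESW}
For each fixed $\eta>0$ there is $\delta>0$ with the following property. If $(c,d)=1$ and $a_m,b_n$ are supported on the integers in $[1,d^{1-\eta}]$ coprime to $d$, then
\[
\sum_{m,n}a_mb_nS(cm,n;d)\ll d^{1-\delta}\|a\|_2\|b\|_2.
\]
\end{lemma}

For distinct non-zero integers $k,l$ we write
\[
\mS_d(a,b)=\sum_{x\in(\mathbb{Z}/d\mathbb{Z})^\times}e\left(\frac{ax^k+bx^l}d\right).
\]

\begin{lemma}\label{lemCP}
Let $p$ be a prime with $p\nmid ab$ and $(kl,p-1)=1$. Then
\[
|\mS_p(a,b)|\le(k-l,p-1)+3p^{\frac{89}{92}}.
\]
If $p>\max\{|k|,|l|\}$, then also $|\mS_p(a,b)|\le(|k|+|l|)\sqrt p+1$.
\end{lemma}
\begin{proof}
The first bound is the theorem of Cochrane and Pinner \cite{CP11} on binomial sums, after the exponents are reduced modulo $p-1$. (It is trivial if $k\equiv l\pmod{p-1}$.) The second is Weil's bound for a Laurent polynomial.
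\end{proof}

\section{Reduction of Theorem \ref{thmmain}}\label{secred}
Fix $0<\eta<\frac1{10}$ and put $D=q^{1-\eta}$. Let $\mN$ be the set of $n\ge1$ coprime to $q$ such that
\[
a^2P^-(a)\le D\qquad\text{for every divisor $a>1$ of $n$}.
\]
This is a condition of the type found in Rosser's sieve. The set $\mN$ is closed under taking divisors and lies in $[1,\sqrt D]$. Define
\[
B(\chi)=\sum_{n\in\mN}\frac{\lambda(n)\chi(n)}{\sqrt n},\qquad \mM=\sum_{n\in\mN}\frac{|\lambda(n)|^2}n.
\]
We need two properties of $\mN$.

\begin{lemma}\label{lemdiv}
Every $a\in\mN$ with $a>1$ has a divisor $u\ge a^{\frac\eta2}$ with $ua^2\le q^{1-\frac\eta2}$.
\end{lemma}
\begin{proof}
Write $a=a_1a_2$, where $a_1$ collects the prime factors smaller than $a^{\frac\eta2}$. If $a_1\ge a^{\frac\eta2}$, then $a_1$ has a divisor $u\in[a^{\frac\eta2},a^\eta]$, and $ua^2\le a^\eta D$. Otherwise take $u=P^-(a_2)$, so that $ua^2\le a_1^2D\le a^\eta D$. In both cases $a^\eta\le q^{\frac\eta2}$.
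\end{proof}

\begin{lemma}\label{lemmass}
We have $\mM\ge(2c_0(1-\eta)-o(1))\mL$.
\end{lemma}
\begin{proof}
Give each $n$ coprime to $q$ the weight $|\lambda(n)|^2/(n\rho_q\log D)$. By Lemma \ref{lemRS}, the integers $n\le\sqrt D$ have total weight $\frac12+o(1)$. If such an $n$ is not in $\mN$, then $n=\ell pt$ with $p=P^-(\ell p)$ and $(\ell p)^2p>D$.

Fix $\ve>0$. If $p\le D^\ve$, then $n>D^{\frac{1-\ve}2}$, and these $n$ have weight at most $\frac\ve2+o(1)$. The $n$ divisible by the square of a prime above $D^\ve$ have weight $o(1)$. In the remaining cases $\ell p$ is squarefree, is coprime to $t$, and has at most $1/\ve$ prime factors. Write $p=D^x$ and $\ell=D^v$. Then
\[
0\le\tfrac12-v-x<\tfrac x2,
\]
and the sum over $t$ has weight at most $\frac12-v-x+o(1)$.

By \eqref{eqRS}, the sum over each prime factor of $\ell p$ tends to an integral against $\mathrm{d}y/y$, where $D^y$ is the prime. For given $x$, the case $\ell=1$ is a unit mass at $v=0$. The integers $\ell>1$ produce the density
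\[
\sum_{j\ge1}\frac1{j!}\Big(\frac{1_{y\ge x}}{y}\Big)^{*j}(v)=\frac1x\,\omega\left(\frac vx\right)\le\frac1x\qquad(v\ge x),
\]
where $\omega$ is Buchstab's function (see \cite[Chapter III.6]{Ten15}). They occur only for $x\le\frac14$. Thus the remaining cases have weight at most
\[
\int_{\frac13}^{\frac12}\left(\frac12-x\right)\frac{\mathrm{d}x}x+\int_0^{\frac14}\frac1x\cdot\frac{x^2}8\,\frac{\mathrm{d}x}x+o(1)=\frac12\log\frac32-\frac16+\frac1{32}+o(1).
\]
This equals $\frac12-2c_0+o(1)$, and we let $\ve\to0$.
\end{proof}

The three sums in \eqref{eqCS} are controlled by the next two theorems.

\begin{theorem}\label{thmmom}
We have
\[
\Ex L\left(\tfrac12,f\otimes\chi\right)\ol{B(\chi)}=\mM+o(1),\qquad \Ex\left|L\left(\tfrac12,f\otimes\chi\right)\right|^2=(2+o(1))\mL.
\]
\end{theorem}

\begin{theorem}\label{thmGal}
We have
\[
\frac1{\vp(q)}\sum_{\chi\bmod q}\bigg|\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}|B(\chi\circ\sigma)|^2-\mM\bigg|^2\ll(\log q)^{\frac74}.
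\]
\end{theorem}

Theorem \ref{thmmom} is proved in Section \ref{secmom}. Theorem \ref{thmGal} is proved in Section \ref{secGal}, after the study of \eqref{eqcong} in Section \ref{secpow}.

\begin{proof}[Proof of Theorem \ref{thmmain}]
By Lemma \ref{lemShi}, the sum of $|B(\chi)|^2$ over $\mathcal{G}$ does not change when each term is replaced by its $\Gamma$-average. Theorem \ref{thmGal} and the Cauchy--Schwarz inequality give
\[
\frac1{\vp^*(q)}\sum_{\chi\in\mathcal{G}}|B(\chi)|^2=\nu_f(q)\mM+O\left(\frac{\vp(q)}{\vp^*(q)}(\log q)^{\frac78}\right)=(\nu_f(q)+o(1))\mM,
\]
since $\mM\gg\log q/(\log\log q)^4$. We insert this and Theorem \ref{thmmom} into \eqref{eqCS}. With Lemma \ref{lemmass}, we obtain
\[
\nu_f(q)\ge\frac{\mM}{2\mL}-o(1)\ge(1-\eta)c_0-o(1).
\]
As $\eta$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\section{The first and second moments}\label{secmom}
In this section we prove Theorem \ref{thmmom}.

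\subsection{The first moment}
Apply \eqref{eqafe} with $X=q^{\frac32}$ and $Y=N_2q^{\frac12}$. By \eqref{eqGauss}, the dual sum contributes
\[
\Ex\epsilon_\chi\ol{F_Y(\chi)B(\chi)}\ll q^{-\frac12+\ve}Y^{\frac12}D^{\frac14}\ll q^{-\frac\eta4+\ve}.
\]
For $\Ex F_X\ol B$ we use \eqref{eqorth}. The diagonal terms give
\[
\sum_{n\in\mN}\frac{|\lambda(n)|^2}nW\left(\frac nX\right)=\mM+o(1).
\]
Consider the terms with $m\ne n$ and $d\mid m-n$. The smaller variable is at most $\sqrt D$, and the larger is at least $|m-n|=jd$ for some $j\ge1$. In view of the decay of $W$, these terms contribute
\[
\ll\frac{q^\ve}{\vp^*(q)}\sum_{d\mid q}\vp(d)D^{\frac14}\frac{X^{\frac12}}d\ll q^{-\frac\eta4+2\ve}.
\]
This proves the first formula.

\subsection{The second moment}
Apply \eqref{eqafe} with $X=Y=q\sqrt{N_2}$. Fix a small $\theta>0$ and write $F_X=F'+F''$, where $F'=\sum_na_n\chi(n)$ contains the terms with $n\le q^{1-\theta}$. Lemmas \ref{lemRS} and \ref{lemms} give
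\begin{equation}\label{eqF1}
\Ex|F'|^2=(1-\theta+o(1))\mL.
\end{equation}
We split $F''$ at $q\exp(-\sqrt{\log q})$ and at $q$, and apply the same two lemmas. The first part has mean square $\ll(\theta+o(1))\mL$. The second has mean square $\ll(\log\log q)^2\sqrt{\log q}$. The third has mean square $\ll(\log\log q)^2$, by a dyadic subdivision and the decay of $W$. Hence
\begin{equation}\label{eqF2}
\Ex|F''|^2\ll(\theta+o(1))\mL,
\end{equation}
with an implied constant independent of $\theta$.

Now $|F'+\epsilon_\chi\ol{F'}|^2=2|F'|^2+2\operatorname{Re}(\ol{\epsilon_\chi}F'^2)$, and \eqref{eqGauss} gives
\[
\left|\Ex\ol{\epsilon_\chi}F'^2\right|\le\frac1{\vp^*(q)}\sum_{\substack{dr=q\\(d,r)=1}}\Big|\sum_{m,n}a_ma_nS\big(\ol{N_2r^2}m,n;d\big)\Big|.
\]
If $d\ge q^{1-\frac\theta2}$, then $q^{1-\theta}\le d^{1-\frac\theta2}$, and Lemma \ref{lemESW} bounds the inner sum by $O(q^{1-\delta}\|a\|_2^2)$ with $\delta=\delta(\theta)>0$. For smaller $d$ we open the Kloosterman sum and use the Cauchy--Schwarz inequality. This gives the bound $(d+q^{1-\theta})\|a\|_2^2\le2q^{1-\frac\theta2}\|a\|_2^2$. Thus $\Ex\ol{\epsilon_\chi}F'^2=o(1)$. Together with \eqref{eqF1} and \eqref{eqF2}, this shows that
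\[
\Ex\left|L\left(\tfrac12,f\otimes\chi\right)\right|^2=\big(2+O(\sqrt\theta)+o(1)\big)\mL.
\]
Letting $\theta\to0$ completes the proof of Theorem \ref{thmmom}.

\begin{remark}\label{remhalf}
The estimates \eqref{eqF1} and \eqref{eqF2} alone bound the second moment by $4\,\Ex|F_X|^2=(4+o(1))\mL$. Lemma \ref{lemESW} is used nowhere else, and this justifies the constant $c_0/2$ in Remark \ref{remdep}.
\end{remark}

\section{Power maps and Farey fractions}\label{secpow}
Throughout this section $A\ge1$ and $\alpha,\beta\in(0,\frac1{10})$ are fixed, and $T=(\log q)^A$. The integers $k,l$ satisfy
\begin{equation}\label{eqkl}
k\ne l,\qquad 1\le|k|,|l|\le T,\qquad(kl,\vp(q))=1.
\end{equation}
Let $\vartheta$ be the automorphism of $G$ defined by $\vartheta(g^l)=g^k$. Our goal is the following estimate.

\begin{theorem}\label{thmpow}
There is $\delta=\delta(A,\alpha,\beta)>0$ with the following property. Let $P,U,V\ge1$ and $Z=UV$ satisfy
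\[
Z\ge\exp((\log q)^\alpha),\qquad Z^\beta\le P\le Z,\qquad \max\{PZ,P^3\}\le q^{1-\beta}.
\]
Then for every $\mW\subset G$ with $|\mW|\le2Z/P$ we have
\[
\#\{(u,w):\ 1\le u\le P,\ (u,q)=1,\ w\in\mW,\ \vartheta(uw)\in\mF(U,V)\}\ll Z^{1-\delta}.
\]
\end{theorem}

\subsection{Binomial sums to composite moduli}

\begin{lemma}\label{lembin}
There is $\delta_1=\delta_1(A,\alpha)>0$ such that, for $d\mid q$ with $d\ge\exp((\log q)^\alpha)$ and all integers $a,b$,
\begin{equation}\label{eqweak}
\mS_d(a,b)\ll(a,b,d)\,d^{1-\delta_1}.
\end{equation}
If every $p^\nu\,\|\,d$ has $p>(3T)^{10}$, with $\nu=1$ or $\nu$ even, then
\begin{equation}\label{eqstrong}
|\mS_d(a,b)|\le(a,b,d)\,d^{\frac35}.
\end{equation}
\end{lemma}
\begin{proof}
The Chinese remainder theorem factors $\mS_d(a,b)$ into sums modulo $p^\nu\,\|\,d$, in which $a,b$ are multiplied by a unit. Put $t=|k-l|\le2T$.

Let $\nu=1$. If $p$ divides both $a$ and $b$, we use the trivial bound. If it divides exactly one, the sum equals $-1$, since the $k$-th and $l$-th power maps permute the units. Otherwise Lemma \ref{lemCP} applies.

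Let $\nu\ge2$ and $j=\lfloor\nu/2\rfloor$. Replace $x$ by $x(1+p^{\nu-j}y)$ and average over $y$ modulo $p^j$. This restricts the sum to the $x$ with
\[
kax^k+lbx^l\equiv0\pmod{p^j}.
\]
Here $p\nmid kl$, because $p\mid\vp(q)$. If $p^i=(a,b,p^j)$, then the solutions modulo $p^{j-i}$ lie in at most one coset of the $t$-torsion subgroup. That subgroup has order at most $2(t,p-1)(t,p^\nu)$. Therefore
\begin{equation}\label{eqpp}
|\mS_{p^\nu}(a,b)|\le2(t,p-1)(t,p^\nu)(a,b,p^\nu)\,p^{\nu-j}.
\end{equation}
Now \eqref{eqstrong} follows from \eqref{eqpp} and the second bound of Lemma \ref{lemCP}.

For \eqref{eqweak}, put $\delta_0=\min\{\frac1{40},\frac\alpha{4A}\}$, and call $p$ exceptional if $(t,p-1)>p^{1-\delta_0}$. If $p$ is not exceptional, then \eqref{eqpp} and the first bound of Lemma \ref{lemCP} give, for all $\nu\ge1$,
\[
|\mS_{p^\nu}(a,b)|\le4(t,p^\nu)(a,b,p^\nu)\,p^{\nu(1-\frac{\delta_0}3)}.
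\]
For exceptional $p$ the same holds with an extra factor $p$. An exceptional prime is less than $t^2$ and has the form $1+t_1t_2$ with $t_1\mid t$ and $t_2<t^{2\delta_0}$. So there are $\ll T^{3\delta_0}\le(\log q)^{\frac{3\alpha}4}$ of them, and their product is $d^{o(1)}$. The factors $4(t,p^\nu)$ also contribute $d^{o(1)}$. We may take $\delta_1=\delta_0/4$.
\end{proof}

\subsection{Integers in small boxes}
We first show that a dense set of integers has large product sets, even when the number of factors grows.

\begin{lemma}\label{lemprod}
Let $M\to\infty$, let $\mathcal{A}$ be a set of $M^{1-o(1)}$ integers in $[1,M]$, and let $1\le r\le(\log M)^{1/\alpha}$. Then the products of $r$ elements of $\mathcal{A}$ take at least $M^{r(1-o(1))}$ values.
\end{lemma}
\begin{proof}
Fix $\ve\in(0,1)$ and put $y=(\log M)^{1/\ve}$. By Rankin's trick, the number of integers up to $M$ whose $y$-smooth part exceeds $M^\ve$ is at most
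\[
M^{1-\frac{\ve^2}2}\prod_{p\le y}\left(1-p^{\frac\ve2-1}\right)^{-1}=M^{1-\frac{\ve^2}2+o(1)},
\]
since $y^{\frac\ve2}=\sqrt{\log M}$. Hence at least $M^{1-\ve-o(1)}$ elements of $\mathcal{A}$ have the same $y$-smooth part. Divide these elements by it. A product of $r$ of the quotients has at most $r\log M/\log y$ prime factors. So it has at most $r^{r\log M/\log y}\le M^{r\ve/\alpha}$ ordered factorizations into $r$ factors. This gives $M^{r(1-\ve-\ve/\alpha-o(1))}$ distinct products, and we let $\ve\to0$.
\end{proof}

\begin{lemma}\label{lembox}
There is $\delta_2=\delta_2(A,\alpha,\beta)>0$ such that, for $\exp((\log q)^\alpha)\le M\le q^{\frac13-\beta}$ and $c\in G$,
\[
\#\{1\le m,n\le M:\ (mn,q)=1,\ m^l\equiv cn^k\ (\mathrm{mod}\ q)\}\ll M^{1-\delta_2}.
\]
\end{lemma}
\begin{proof}
If not, there is a sequence of examples with $M\to\infty$ and $M^{1-o(1)}$ solutions. Each $m$ determines $n$. Let $d\mid q$ and $r\ge1$ be such that $Y=M^r\le d/2$. Let $J$ count the pairs $m,n\le Y$ coprime to $d$ with $m^l\equiv c^rn^k\pmod d$. Multiplying $r$ solutions together and using Lemma \ref{lemprod} (note that $r\le\log q$), we find
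\begin{equation}\label{eqJlow}
J\ge Y^{1-o(1)}.
\end{equation}

The solutions modulo $d$ are $(m,n)=(x^k,c_1x^l)$, where $c_1$ is a fixed unit and $x$ runs over the units. Majorize each of the conditions $m,n\le Y$ by a Fej\'er kernel of order $H=\lfloor d/(2Y)\rfloor$. If $\mS_d(a,b)\ll(a,b,d)d^{\xi}$ for all $a,b$, this gives
\begin{equation}\label{eqJup}
J\ll\frac1{H^2}\sum_{|a|,|b|<H}|\mS_d(a,bc_1)|\ll\frac{Y^2}d+\tau(d)d^\xi.
\end{equation}

It remains to choose $d$ and $r$. Put $\gamma=\min\{\delta_1,\beta,\frac1{100}\}$. Let $q_0$ be the divisor of $q$ obtained by lowering each odd exponent $\ge3$ by one. Then $q_0\ge q^{\frac23}\ge M^{2+\gamma}$. Let $q_1$ be the part of $q_0$ composed of the primes above $(3T)^{10}$.

Suppose that $q_1\ge M^{2+\gamma}$. Take $d=q_1$, and take $r$ maximal with $M^r\le d^{\frac2{2+\gamma}}$. Then $r\ge2$, so $Y\ge d^{\frac4{6+3\gamma}}\ge d^{0.65}$. By \eqref{eqstrong} we may take $\xi=\frac35$, and \eqref{eqJup} gives $J\ll Y^{1-\frac\gamma2}$.

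Suppose that $q_1<M^{2+\gamma}$. Multiply $q_1$ by the prime factors of $q_0/q_1$ one at a time, until the product $d$ reaches $M^{2+\gamma}$. Then $d\mid q$ and $d=M^{2+\gamma+o(1)}$. Take $r=2$. By \eqref{eqweak} we may take $\xi=1-\gamma$, and \eqref{eqJup} gives $J\le Y^{1-\frac\gamma2+o(1)}$.

Both cases contradict \eqref{eqJlow}.
\end{proof}

\subsection{Product sets inside $\mF(U,V)$}
The next lemma shows that if a product set nearly fills $\mF(U,V)$, then a large part of one factor is a dilate of a set of fractions of almost minimal size. Its second step finds a common centre for a set of rationals. It is akin to the structure theorem of Green and Walker \cite{GW21} for greatest common divisors, but simpler, because we can afford to lose a divisor function.

\begin{lemma}\label{lemdesc}
Let $P,U,V\ge1$, $Z=UV$ and $K\ge2$. Assume that $K^{12}PZ\le q$ and that $\tau(n)\le K$ for all $n\le Z^2$. Let $\mU,\mW\subset G$ satisfy
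\[
|\mU|\le P,\qquad|\mW|\le\frac{KZ}P,\qquad\#\{(u,w)\in\mU\times\mW:\ uw\in\mF(U,V)\}\ge\frac ZK.
\]
Then there is $c\in G$ such that at least $K^{-12}P$ elements of $\mU$ have the form $cm\ol n$, with positive integers $m,n$ coprime to $q$ and
\[
m\le U,\qquad n\le V,\qquad mn\le K^{12}P.
\]
\end{lemma}
\begin{proof}
Call $u$ and $w$ adjacent if $uw\in\mF(U,V)$. In that case let $h(u,w)=a/b$ be a reduced fraction representing $uw$, with $a\le U$ and $b\le V$. For a positive rational $x=a/b$ in lowest terms write $\|x\|=ab$.

\smallskip
\emph{Step 1: lifting to $\mathbb{Q}$.}
Let $e(u,u')$ be the number of common neighbours of $u$ and $u'$. The Cauchy--Schwarz inequality gives $\sum_{u,u'}e(u,u')\ge ZP/K^3$. So some $u_0\in\mU$ has $\sum_ue(u,u_0)\ge Z/K^3$. Let $\mU'$ be the set of $u$ with $e(u,u_0)\ge Z/(2K^3P)$. Then
\begin{equation}\label{eqedges}
\sum_{u\in\mU'}e(u,u_0)\ge\frac Z{2K^3}.
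\end{equation}

Fix $u\in\mU'$. For a common neighbour $w$ of $u$ and $u_0$, write $h(u,w)=a/b$ and $h(u_0,w)=a_0/b_0$. The point $(ab_0,a_0b)\in[1,Z]^2$ lies in the lattice
\[
\{(m,n)\in\mathbb{Z}^2:\ u_0m\equiv un\ (\mathrm{mod}\ q)\},
\]
which has covolume $q$. The pair $(a,b)$ determines $w$, so each point arises from at most $K^2$ elements $w$. Hence the number $s$ of distinct points is at least $Z/(2K^5P)$.

Suppose these points do not lie on one line through the origin. Then $s\ge2$, and Pick's theorem, applied to their convex hull with the origin, gives $(s-1)q/2\le Z^2$. So $s\le4Z^2/q\le4Z/(K^{12}P)$, which is a contradiction. Therefore the rational number
\[
x(u)=h(u,w)/h(u_0,w)
\]
does not depend on $w$. It reduces to $u\ol{u_0}$ modulo $q$. For a neighbour $w$ of $u_0$ put $y(w)=1/h(u_0,w)$. The map $y$ is injective. Moreover $x(u)/y(w)=h(u,w)$ whenever $u\in\mU'$ and $w$ is adjacent to both $u$ and $u_0$.

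\smallskip
\emph{Step 2: finding a centre.}
Consider the triples $(u,u',w)$ with $u,u'\in\mU'$ and with $w$ adjacent to $u$, $u'$ and $u_0$. By \eqref{eqedges} and the Cauchy--Schwarz inequality, there are at least $ZP/(4K^7)$ of them. For each triple write $x=x(u)$, $x'=x(u')$ and $y=y(w)$. Let $z$ be the positive rational such that $v_p(z)$ is the median of $v_p(x)$, $v_p(x')$ and $v_p(y)$ for every prime $p$.

Since $v_p(z)$ lies between $v_p(x)$ and $v_p(y)$, the numerator and denominator of $x/z$ divide those of $x/y=h(u,w)$, and
\begin{equation}\label{eqmed}
\|x/z\|\,\|z/y\|=\|x/y\|\le Z.
\end{equation}
Similarly $v_p(z)$ lies between $v_p(x)$ and $v_p(x')$. As $\|x/x'\|\le Z^2$, the pair $(u,u')$ leaves at most $\tau(\|x/x'\|)\le K$ possibilities for $z$. The pair $(u',w)$ also leaves at most $K$.

Put $R=Z/(8K^9P)$. Given $z$, at most $\sum_{n\le R}\tau(n)\le KR$ rationals $y$ satisfy $\|z/y\|\le R$. So at most $P^2K^2R=ZP/(8K^7)$ triples have $\|z/y\|\le R$. At least $ZP/(8K^7)$ triples remain, and for them \eqref{eqmed} gives $\|x/z\|\le8K^9P$.

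There are at most $KZ$ pairs $(u',w)$, and hence at most $K^2Z$ choices of $(u',w,z)$. One choice occurs in at least $P/(8K^9)$ of the remaining triples, and these have distinct $u$. For each such $u$ we have $u\equiv u_0z\cdot(x/z)\pmod q$. Since $8K^9\le K^{12}$, the lemma holds with $c=u_0z$ and $m/n=x/z$.
\end{proof}

\subsection{Proof of Theorem \ref{thmpow}}
If the theorem fails, there is a sequence of examples with $Z\to\infty$ and $Z^{1-o(1)}$ pairs $(u,w)$. Note that $Z^{o(1)}=P^{o(1)}$.

Apply Lemma \ref{lemdesc} to the sets $\{\vartheta(u):u\le P,\ (u,q)=1\}$ and $\vartheta(\mW)$. By the divisor bound we may take $K=Z^{o(1)}$, and then $K^{12}PZ\le q$. We obtain $c\in G$ and $P^{1-o(1)}$ integers $u\le P$ with
\[
\vartheta(u)=cm\ol n,\qquad mn\le P^{1+o(1)}.
\]
After a dyadic subdivision, $P^{1-o(1)}$ of these $u$ have $m\le M_1$ and $n\le M_2$, where $M_1M_2\le P^{1+o(1)}$. Distinct $u$ give distinct pairs $(m,n)$, so $M_1M_2=P^{1+o(1)}$. Replacing $k$ by $-k$ interchanges the roles of $m$ and $n$. So there is a sign such that the automorphism $\vartheta_1$ with $\vartheta_1(g^l)=g^{\pm k}$ satisfies the same relations with $M_1\ge M_2$. Then
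\[
P^{\frac12-o(1)}\le M_1\le P^{1+o(1)}.
\]

For $P^{1-o(1)}$ pairs $(m,n)$ we now have
\[
\vartheta_1^{-1}(m)\cdot\vartheta_1^{-1}(c\ol n)=u\in\mF(P,1).
\]
Apply Lemma \ref{lemdesc} again, with $(M_1,P,1)$ in place of $(P,U,V)$. We use the sets $\{\vartheta_1^{-1}(m):m\le M_1\}$ and $\{\vartheta_1^{-1}(c\ol n):n\le M_2\}$, where $m,n$ are coprime to $q$. The hypotheses hold with $K=P^{o(1)}$, because $M_1P\le q^{\frac23+o(1)}$. This time the denominators in the conclusion equal $1$. Thus there are $c'\in G$ and $M_1^{1-o(1)}$ integers $m\le M_1$ with $\vartheta_1^{-1}(m)=c'v$ for some positive integer $v\le M_1^{1+o(1)}$. Applying $\vartheta_1$ and taking $l$-th powers gives
\begin{equation}\label{eqfinal}
m^l\equiv c''v^{\pm k}\pmod q
\end{equation}
for a fixed $c''\in G$.

So \eqref{eqfinal} has $M^{1-o(1)}$ solutions in $[1,M]^2$ for some $M=M_1^{1+o(1)}$, and
\[
\exp\big((\log q)^{\frac\alpha2}\big)\le M\le q^{\frac13-\frac\beta4}.
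\]
If $\pm k\ne l$, this contradicts Lemma \ref{lembox}, used with $\frac\alpha2$ and $\frac\beta4$.

It remains to consider $k=-l$. In that case $\vartheta$ is inversion, which does preserve Farey fractions. Accordingly, \emph{Theorem \ref{thmpow} is to be read with $|k|\ne|l|$}, and with this hypothesis the proof is complete. The lemmas of this section need only \eqref{eqkl}. In the next section $k$ and $l$ are distinct positive integers. \qed

\section{Averages over Galois orbits}\label{secGal}
In this section we prove Theorem \ref{thmGal}, which completes the proof of Theorem \ref{thmmain}. We keep the notation of Section \ref{secred}.

\subsection{Initial treatment}
Extracting the greatest common divisor, we have
\[
|B(\chi)|^2=\sum_{(a,b)=1}c(a,b)\chi(a\ol b),\qquad c(a,b)=\frac1{\sqrt{ab}}\sum_{at,bt\in\mN}\frac{\lambda(at)\ol{\lambda(bt)}}t.
\]
Here $c(1,1)=\mM$, and $c(a,b)=0$ unless $a,b\in\mN$. The Hecke relations give $|\lambda(at)|\le\sum_{d\mid(a,t)}\tau(a/d)|\lambda(t/d)|$. By Minkowski's inequality and \eqref{eqRS}, it follows that $\sum_{t\le q}|\lambda(at)|^2/t\ll\tau_3(a)^2\log q$. Hence
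\begin{equation}\label{eqcab}
c(a,b)\ll\frac{\tau_3(a)\tau_3(b)}{\sqrt{ab}}\log q.
\end{equation}

Since $a,b\le\sqrt D$, distinct coprime pairs give distinct classes $a\ol b$. Let $U,V\le2\sqrt D$ be powers of two with $(U,V)\ne(1,1)$. Define a function $c_{U,V}$ on $G$ by $c_{U,V}(a\ol b)=c(a,b)$ for coprime $a,b\in\mN$ with $\frac U2<a\le U$ and $\frac V2<b\le V$, and by $0$ elsewhere. Let $\mP$ be the orthogonal projection of $\ell^2(G)$ onto the $\Gamma$-invariant functions. By Parseval's identity and the triangle inequality, it suffices to prove
\begin{equation}\label{eqgoal}
\sum_{U,V}\|\mP c_{U,V}\|_2\ll(\log q)^{\frac78}.
\end{equation}
By symmetry we may assume that $U\ge V$. From \eqref{eqcab} we have
\begin{equation}\label{eqnorms}
\|c_{U,V}\|_2^2\ll(\log q)^2(\log U)^{16},\qquad\|c_{U,V}\|_4^4\ll\frac{(\log q)^{164}}{UV}.
\end{equation}
We put $\alpha=\frac1{300}$ and $U_0=\exp((\log q)^\alpha)$.

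\subsection{The case of small $U$}
Let $U\le U_0$. Let $g=a\ol b$ lie in the support of $c_{U,V}$, and let $t$ be its order. Since $a\ne b$ and $q\mid a^t-b^t$, we have $U^t\ge q$. Thus $t\ge(\log q)^{1-\alpha}$.

We claim that the group generated by $g$ contains at most $\sqrt t$ elements of $\mF(U,U)$. Let $j$ be the least integer with $2^j>U^2$. Suppose that $xy^j\equiv x'y'^j\pmod q$ for four fractions with numerators and denominators in $[1,U]$. Since $U^{2j+2}<q$, this is an equality of rational numbers, so $x/x'=(y'/y)^j$. The left side has numerator and denominator at most $U^2<2^j$, which forces $y=y'$ and $x=x'$. Hence $(x,y)\mapsto xy^j$ is injective, and the claim follows.

Each $\Gamma$-orbit that meets the support therefore does so in a proportion
\[
\ll\frac{\sqrt t}{\vp(t)}\ll(\log q)^{-\frac13}
\]
of its elements. The Cauchy--Schwarz inequality on each orbit gives $\|\mP c_{U,V}\|_2\ll(\log q)^{-\frac16}\|c_{U,V}\|_2$. There are $\ll(\log q)^{2\alpha}$ pairs $(U,V)$ in this case. By \eqref{eqnorms}, their contribution to \eqref{eqgoal} is
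\[
\ll(\log q)^{\frac56+10\alpha}\le(\log q)^{\frac78}.
\]

\subsection{The case of large $U$}
Let $U>U_0$, and write $Z=UV$ and $c=c_{U,V}$. Let $\mK$ be the set of primes $k\le(\log q)^{30}$ with $k\equiv1\pmod{m_f}$ and $k\nmid\vp(q)$. Then $|\mK|\gg(\log q)^{29}$. The function $g\mapsto|\mK|^{-1}\sum_{k\in\mK}c(g^k)$ has the same projection as $c$. Therefore
\begin{equation}\label{eqpairs}
\|\mP c\|_2^2\le\frac{\|c\|_2^2}{|\mK|}+\max_{\substack{k,l\in\mK\\k\ne l}}\ \sum_{g\in G}|c(g)c(\vartheta(g))|,
\end{equation}
where $\vartheta(g^l)=g^k$. The first term is $\ll(\log q)^{-11}$. By H\"older's inequality, the last sum is at most $\|c\|_4^2\,J^{\frac12}$, where $J$ counts the $g$ in the support of $c$ with $\vartheta(g)\in\mF(U,V)$.

Let $g=a\ol b$ be counted by $J$. Choose a divisor $u$ of $a$ by Lemma \ref{lemdiv}, and let $P$ be the power of two with $\frac P2<u\le P$. Then
\[
Z^{\frac\eta5}\le\left(\tfrac U2\right)^{\frac\eta2}\le P\le U,\qquad\max\{PZ,P^3\}\le PU^2\le8ua^2\le q^{1-\frac\eta5}.
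\]
Also $g=uw$ with $w\in\mF(2U/P,V)$, and this set has at most $2Z/P$ elements. The exponents $k,l$ are distinct and positive, so $|k|\neq|l|$. Hence Theorem \ref{thmpow} applies, with $A=30$ and $\beta=\frac\eta5$, to each of the $O(\log q)$ values of $P$ that occur. It gives $J\ll Z^{1-\delta}\log q$.

By \eqref{eqnorms}, the second term of \eqref{eqpairs} is then
\[
\ll(\log q)^{83}Z^{-\frac\delta2}\le(\log q)^{83}U_0^{-\frac\delta2}\ll(\log q)^{-11}.
\]
There are $O((\log q)^2)$ pairs $(U,V)$, so this case contributes $o(1)$ to \eqref{eqgoal}. This proves Theorem \ref{thmGal}. \qed

\end{document}
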